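\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\C{\mathbb{C}}
\newcommand\calH{\mathcal{H}}
\newcommand\calL{\mathcal{L}}
\newcommand\calE{\mathcal{E}}
\newcommand\calB{\mathcal{B}}
\newcommand\Area{\mathbf{A}}
\newcommand\eps{\varepsilon}
\newcommand\weakto{\rightharpoonup}
\newcommand\LL{\,\llcorner\,}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Diss}{Diss}
\DeclareMathOperator{\Lip}{Lip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
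\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\begin{center}
{\LARGE Derivation of the flow rule of crystal plasticity\\[1mm]
from the glide of dislocations in three dimensions}\\[5mm]
Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.85\textwidth}
We prove that the rate-independent motion of dislocation lines in a three-dimensional, linearly elastic crystal converges to the quasistatic evolution of crystal plasticity. The lines interact through their singular elastic field. They may form arbitrary networks, nucleate, react and annihilate, but they may not climb. When their number is proportional to the logarithm of the inverse core radius, the limit is strain-gradient plasticity with Schmid's law and a back stress. When it is larger, the limit is classical perfect plasticity. The proof rests on an isoperimetric inequality for volume-preserving slip, which shows that macroscopically invisible dislocations can be removed at vanishing dissipation. In single slip this mechanism is absent, and we show that the plastic strain then fails to determine the macroscopic response.
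\end{minipage}
\end{center}

\section{Introduction}

Metals flow because dislocation lines glide through their lattice. Continuum plasticity summarizes this process in a stored energy, a yield condition and a flow rule. It is a long-standing aim to obtain all three from a model that resolves the individual lines. In this paper we do so in three dimensions, for linearized elasticity and rate-independent friction.

The stored energy is the best understood of the three. For point dislocations in the plane, a strain-gradient energy was derived by $\Gamma$-convergence in \cite{GLP}, see also \cite{MSZ,Gin}. Conti, Garroni and M\"uller \cite{CGM} treated arbitrary curves in one slip plane, starting from the Peierls--Nabarro model of \cite{KCO}. Their limit is the sum of a long-range elastic energy and a self-energy with linear growth in the dislocation density, and they leave the unconstrained three-dimensional problem open. In three dimensions the line-tension limit was obtained for dilute configurations in \cite{CGO,GMS,CGMa}, and line-tension energies were homogenized in \cite{FG}. The interaction of many small loops is studied in \cite{Ste}.

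Less is known about the evolution. Continuum limits have been proved for straight parallel dislocations \cite{MPS,GMPS} and for scalar models in one slip plane \cite{FIM}. For three-dimensional networks, rate-independent evolutions were constructed in \cite{Rin}, and the passage from lines to densities is formulated as a central problem in \cite{Rin26}. The work closest to ours is that of Bonicatto, Rindler and Turnbull \cite{BRT}, who carry out this passage for the model of \cite{Rin26}. In that model the singular self-stress of the lines is neglected and a line tension is postulated instead. Each Burgers vector is carried by a current of its own, and climb has a finite cost.

Here we keep the full elastic energy, so that the strain-gradient term has to emerge in the limit. Lines with different Burgers vectors react freely, and climb is forbidden. No separation or regularity of the lines is assumed, since the evolution would not preserve it. We show that the microscopic evolutions exist and that they converge to solutions of single-crystal plasticity. In the scaling of \cite{CGM} the limit is a gradient theory of Gurtin's type \cite{Gur}, with a defect energy of degree one as in \cite{OO}.

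Such a result does not follow from $\Gamma$-convergence of the energy. A sequence of microscopic states may contain dislocations which cancel in the limit but still store energy. They are called statistically stored. The plastic strain can obey a closed law only if these dislocations do not record the history of the material. With climb, nearby opposite lines annihilate by sweeping the small area between them. Without climb this area cannot be swept, because doing so changes the volume, and the excess volume has to be carried by glide to some other place, possibly far away. Our main tool, Theorem \ref{thglide}, bounds the cost of this transport. The issue is a real one. In single slip the statistically stored dislocations survive and change the yield stress (Proposition \ref{propsingle}).

\medskip

We turn to the model. Let $\calL\subset\R^3$ be the lattice of Burgers vectors. Slip is confined to the closure of a bounded convex open set $\Omega\subset\R^3$, a grain in an infinite elastic medium. We write $|\mu|$ for the variation of a measure and $\|\mu\|:=|\mu|(\R^3)$ for its mass. Curl and divergence act on rows. A \emph{dislocation} and a \emph{slip} are finite, compactly supported measures of the respective forms
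\[
 \mu=b\otimes\xi\,\calH^1\LL\gamma \ \text{ with }\Div\mu=0,
 \qquad
 p=b\otimes n\,\calH^2\LL\Sigma\ \text{ with }\|\curl p\|<\infty .
\]
Here $\gamma$ is a rectifiable set with unit tangent $\xi$, $\Sigma$ is a rectifiable set with unit normal $n$, and $b$ takes values in $\calL$. The curl of a slip is a dislocation. A slip is a \emph{glide} if it preserves volume, that is, if $\tr p=0$, or equivalently $b\cdot n=0$.

The elastic energy density $W(A)=\frac12\C A\cdot A$ depends only on $\sym A$ and is positive definite on symmetric matrices. A compactly supported finite measure $p$ produces the strain $\sym(Du-p)$, where $u$ is the decaying solution of $\Div\C(Du-p)=0$ in $\R^3$. This strain depends only on $\mu=\curl p$, and we denote it by $e[\mu]$. Fix $\kappa>0$ and $0\le\varphi\in C_c^\infty(B_1)$ with integral one, and let $\varphi_\eps(x):=\eps^{-3}\varphi(x/\eps)$. The energy of a dislocation with core radius $\eps$ is
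\begin{equation}\label{eqE}
 E_\eps[\mu]:=\int_{\R^3}W(\varphi_\eps*e[\mu])\,dx+\kappa\|\mu\| .
\end{equation}
The second term is the core energy. It will not appear in the limit.

Friction is described by finitely many slip systems $(b_\alpha,n_\alpha)\in\calL\times S^2$, with $b_\alpha\cdot n_\alpha=0$ and critical stresses $\tau_\alpha>0$. We assume that the matrices $b_\alpha\otimes n_\alpha$ span the space of trace-free matrices, as they do in fcc and bcc crystals. On this space
\[
 R(A):=\min\Bigl\{\sum_\alpha\tau_\alpha|\gamma_\alpha| : A=\sum_\alpha\gamma_\alpha\, b_\alpha\otimes n_\alpha\Bigr\}
\]
is a norm. A trace-free increment $q$ of slip dissipates $R(q):=\int R(dq/d|q|)\,d|q|$. Thus glide on a plane which is not in the list is allowed, at the price of the cheapest combination of listed systems. This accounts for cross-slip.

The number of dislocations is measured by $N=N_\eps\ge1$. We assume that
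\begin{equation}\label{eqscal}
 L:=\ln\frac1\eps,\qquad \frac{L}{N}\to\ell\in[0,\infty)\quad\text{as }\eps\to0 .
\end{equation}
The microscopic states and their energies are
\[
 X_\eps:=\{p: Np\text{ is a glide supported in }\overline\Omega\},\qquad
 F_\eps[p]:=\frac1{N^2}E_\eps[N\curl p].
\]

The limit involves two energy densities. The first is the classical prelogarithmic factor of a straight line,
\begin{equation}\label{eqpsi}
 \psi(b,\xi):=\frac1{4\pi^2}\int_{S^2\cap\xi^\perp}\ \min_{a\in\R^3}W\bigl(b\otimes(k\times\xi)+a\otimes k\bigr)\,d\calH^1(k).
\end{equation}
The integrand vanishes only if $b$ is parallel to $k$, hence $c|b|^2\le\psi(b,\xi)\le C|b|^2$. The second is the norm
\begin{equation}\label{eqg}
 g(A):=\inf\Bigl\{\sum_i\lambda_i\psi(b_i,\xi_i): A=\sum_i\lambda_i\,b_i\otimes\xi_i,\ \lambda_i\ge0,\ b_i\in\calL,\ \xi_i\in S^2\Bigr\},
\end{equation}
which is the three-dimensional form of the density in \cite{CGM}, compare \cite{FG}. Let $X_0$ be the space of trace-free finite measures on $\overline\Omega$, and let
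\begin{equation}\label{eqF0}
 F_0[p]:=\int_{\R^3}W(e[\curl p])\,dx+\ell\int_{\overline\Omega}g\Bigl(\frac{d\curl p}{d|\curl p|}\Bigr)d|\curl p| .
\end{equation}
The last term is omitted if $\ell=0$. We set $F_0[p]=\infty$ if the strain is not in $L^2$, or if $\ell>0$ and $\curl p$ is not a finite measure.

The crystal is loaded by a symmetric, divergence-free stress $\sigma\in C^1([0,T];L^2(\R^3;\R^{3\times3}))$. With $e_\eps[p]:=\varphi_\eps*e[\curl p]$ and $e_0[p]:=e[\curl p]$, the total energy for $\eps\ge0$ is
\[
 \calE_\eps(t,p):=F_\eps[p]+\int_{\R^3}\sigma(t)\cdot e_\eps[p]\,dx .
\]
For smooth fields the last term equals $-\int\sigma\cdot(\varphi_\eps*p)$, which generates the Peach--Koehler force. A state $p\in X_\eps$ is \emph{stable} at time $t$ if
\begin{equation}\label{eqS}
 \calE_\eps(t,p)\le\calE_\eps(t,q)+R(q-p)\quad\text{for all }q\in X_\eps .
\end{equation}
A \emph{quasistatic evolution}, or energetic solution \cite{MR}, is a map $p:[0,T]\to X_\eps$ of bounded energy such that, for all $t$, the state $p(t)$ is stable at time $t$ and
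\begin{equation}\label{eqEB}
 \calE_\eps(t,p(t))+\Diss(p;t)=\calE_\eps(0,p(0))+\int_0^t\!\!\int_{\R^3}\dot\sigma(s)\cdot e_\eps[p(s)]\,dx\,ds .
\end{equation}
Here $\Diss(p;t)$ is the supremum of $\sum_iR(p(t_i)-p(t_{i-1}))$ over all partitions of $[0,t]$. Limits $\eps\to0$ are taken along sequences, and $\weakto$ denotes weak-$*$ convergence of measures.

\begin{theorem}\label{thmain}
Under the above assumptions the following holds.

(i) Let $\eps>0$. Every $p^0\in X_\eps$ which is stable at time $0$ is the initial value of a quasistatic evolution for $\calE_\eps$.

(ii) Let $p_\eps$ be quasistatic evolutions for $\calE_\eps$ with $p_\eps(0)\weakto p^0$ as $\eps\to0$. If $\ell=0$, assume also that $F_\eps[p_\eps(0)]\to F_0[p^0]$. Then there are a subsequence and a quasistatic evolution $p$ for $\calE_0$ such that, for every $t\in[0,T]$,
\[
 p_\eps(t)\weakto p(t),\qquad F_\eps[p_\eps(t)]\to F_0[p(t)],\qquad \Diss(p_\eps;t)\to\Diss(p;t),
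\]
and $e_\eps[p_\eps(t)]\to e_0[p(t)]$ weakly in $L^2$. If $\ell=0$ the strains converge strongly.
\end{theorem}

For example, one may start from the perfect crystal, with $p_\eps(0)=0$ and $\sigma(0)=0$. For $\ell>0$ the initial energies need not be assumed to converge, since stability forces them to.

The geometric result behind Theorem \ref{thmain} compares glide with unconstrained slip. For a dislocation $\mu$ let
\[
 \Area(\mu):=\inf\{\|p\|: p\text{ is a slip, }\curl p=\mu\},\qquad \Vol(\mu):=\int d(\tr p),
\]
where in the second formula $p$ is any slip with $\curl p=\mu$. The volume $\Vol(\mu)$ is well defined, being the integral against $\mu$ of the matrix field with rows $\frac12e_i\times x$. It is invariant under translations, it obeys $|\Vol(\mu)|\le\Area(\mu)$, and it vanishes on curls of glides.

\begin{theorem}\label{thglide}
Let $\mu$ be a dislocation supported in $\overline\Omega$ with $\Vol(\mu)=0$. Then there is a glide $q$ supported in $\overline\Omega$ with $\curl q=\mu$ and
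\[
 \|q\|\le C\,\|\mu\|^{1/2}\bigl(\Area(\mu)^{1/2}+\Area(\mu)^{1/4}\bigr),
\]
where $C$ depends only on $\Omega$ and $\calL$.
\end{theorem}

Theorem \ref{thglide} is proved in Section \ref{secglide}. In Section \ref{seccpt} it is used to remove statistically stored dislocations. Sections \ref{secupper} and \ref{seclower} supply the upper and lower bounds on the energy in the form needed for the evolution. Theorem \ref{thmain} is proved in Section \ref{secevol}, and Section \ref{secsingle} deals with single slip.

\medskip

We end with the mechanical meaning of the limit. Write $\dot p=\sum_\alpha\dot\gamma_\alpha\,b_\alpha\otimes n_\alpha$. For $\eps=0$, conditions \eqref{eqS} and \eqref{eqEB} are the standard weak form of
\[
 |S_\alpha|\le\tau_\alpha,\qquad S_\alpha\dot\gamma_\alpha=\tau_\alpha|\dot\gamma_\alpha|,\qquad
 S_\alpha:=(\sigma+\C e_0[p]-\ell\curl\Phi)\cdot(b_\alpha\otimes n_\alpha),\quad\Phi\in\partial g(\curl p).
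\]
This is Schmid's law with the back stress $\ell\curl\Phi$, which is determined by $\C$ and $\calL$ alone. For $\ell=0$ it reduces to perfect plasticity in the sense of \cite{DDM}, with the yield surface of the crystal.

\begin{remark}\label{remlocal}
Part (ii) also holds for the solutions of the time-incremental problem, with any time step that tends to zero. Moreover, global stability is not essential. If the initial energies are bounded, it suffices that \eqref{eqS} holds for $R(q-p)\le\delta_0$, with any fixed $\delta_0>0$, and that ``$\le$'' holds in \eqref{eqEB}. We do not treat viscous mobility laws or finite strains, and we do not claim uniqueness of the limit evolution.
\end{remark}

\section{Single lines and single scales}\label{secprel}

In a basis of $\calL$, dislocations and slips are triples of integral currents of dimension one and two, and the curl is the boundary operator, see \cite{CGMs}. We use the slicing, deformation and compactness theorems for such currents \cite[4.2.1, 4.2.9, 4.2.17, 4.3]{Fed}. Balls $B_\rho(x)$ are closed, and $\langle\mu,\Phi\rangle:=\int\Phi\cdot d\mu$. Constants $c,C$ may change from line to line.

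Let $\gamma$ be a dislocation supported in a ball of radius $\rho$. It bounds a cone and has integral zero. Hence, for any Lipschitz field $\Phi$ and any kernel $\Theta$,
\begin{equation}\label{eqsmall}
 \Area(\gamma)\le\rho\|\gamma\|,\qquad|\langle\gamma,\Phi\rangle|\le\rho\Lip(\Phi)\|\gamma\|,\qquad
 \|\Theta*\gamma\|_{L^1}\le\rho\|D\Theta\|_{L^1}\|\gamma\| .
\end{equation}
Let $\nu$ be a dislocation and $Q$ a square centered at $0$ with normal $\xi$. The \emph{flux function} $f:=(\nu\xi)*(\calH^2\LL Q)$ gives, for almost every $x$, the total Burgers vector crossing $x+Q$. Since $\Div\nu=0$, its derivative along $\xi$ can be written in terms of derivatives tangential to $Q$. Therefore
\begin{equation}\label{eqflux}
 f\in\calL\ \text{ a.e.},\qquad |Df|\le C\,|\nu|*(\calH^1\LL\partial Q).
\end{equation}
The next lemma is a form of the deformation theorem, in the spirit of \cite{ABO}.

\begin{lemma}\label{lemgrid}
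Let $\nu$ be a dislocation and $0<\rho\le h$. There is a dislocation $P$, supported within distance $2h$ of $\supp\nu$, such that
\[
 \|P\|\le C\|\varphi_\rho*\nu\|_{L^1}+C\frac\rho h\|\nu\| ,
\]
and $\nu-P$ is a finite sum of dislocations, each supported in a ball of radius $h$, whose masses add up to at most $C\|\nu\|$.
\end{lemma}
\begin{proof}
Take a cubic grid of spacing $h$, shifted by a uniformly distributed vector. Almost surely $\nu$ meets the faces in finitely many points. The sum $n$ of $|b|$ over these points has mean at most $C\|\nu\|/h$. In each cube replace $\nu$ by the cone from the center over these points. Then, for each face, replace the broken lines joining the two adjacent centers by one segment, which carries the flux through the face. Call the result $P$. Each replacement subtracts a dislocation supported in a ball of radius $h$, and the total mass of these is at most $\|\nu\|+Chn$.

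The mean of $\|P\|$ is $h^{-2}\sum_{i=1}^3\|f_i\|_{L^1}$, where $f_i$ are the flux functions of the three faces. By \eqref{eqflux},
\[
 \|f_i\|_{L^1}\le\|\varphi_\rho*f_i\|_{L^1}+\rho\|Df_i\|\le h^2\|\varphi_\rho*\nu\|_{L^1}+C\rho h\|\nu\| .
\]
Choose a shift for which both $n$ and $\|P\|$ are at most three times their means.
\end{proof}

Next we split the elastic energy into scales. With $\hat f(k)=\int e^{-ik\cdot x}f\,dx$ we have $\widehat{e[\mu]}=\mathsf T(k)\hat\mu(k)$, where
\[
 \mathsf T(k)A:=\sym\bigl(a\otimes k-i|k|^{-2}\,k\times A\bigr).
\]
Here the cross product acts on rows, and the complex vector $a$ is chosen to minimize the Hermitian extension of $W$. The symbol $\mathsf T$ is smooth for $k\ne0$ and homogeneous of degree $-1$. Fix a real $\chi\in C_c^\infty((1,2))$ with $\int\chi(s)^2ds/s=1$. Define the Schwartz kernel $\Theta$ by $\hat\Theta(k)=\chi(|k|)\mathsf T(k)$, and set
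\[
 \Theta_r(x):=r^{-2}\Theta(x/r),\qquad E_r^*[\mu]:=\int_{\R^3}W(\Theta_r*\mu)\,dx .
\]
By Plancherel's theorem,
\begin{equation}\label{eqLP}
 E_r^*[\mu]=\frac1{(2\pi)^3}\int\chi(r|k|)^2\,W(\mathsf T(k)\hat\mu(k))\,dk,\qquad
 \int W(e[\mu])\,dx=\int_0^\infty E_r^*[\mu]\,\frac{dr}r .
\end{equation}
Let $\mu=b\otimes\xi\,\calH^1\LL\R\xi$ with $b\in\R^3$. Then $\Theta*\mu$ is constant along $\xi$, and its restriction to $\xi^\perp$ has the Fourier transform $\chi(|k|)\mathsf T(k)\,b\otimes\xi$. Plancherel's theorem in $\xi^\perp$ and polar coordinates give
\begin{equation}\label{eqline}
 \int_{\xi^\perp}W(\Theta*\mu)\,d\calH^2=\psi(b,\xi).
\end{equation}
For a dislocation $\gamma$ we write $\Psi(\gamma):=\int\psi(b,\xi)\,d\calH^1$. The following estimate is classical, compare \cite{CGO}.

\begin{lemma}\label{lemone}
If the dislocation $\gamma$ consists of finitely many segments or circles, then
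$\int W(\varphi_\eps*e[\gamma])\,dx\le L\Psi(\gamma)+o(L)$.
\end{lemma}
\begin{proof}
We have $E_r^*[\gamma]=\iint r^{-1}\mathcal K((x-y)/r)\,d\gamma(y)\cdot d\gamma(x)$ with a Schwartz kernel $\mathcal K$. The inner integral is bounded uniformly in $x$ and $r$, because $|\gamma|(B_\rho(x))\le C\rho$. Except at finitely many points $x$ of $\gamma$, it converges as $r\to0$ to the corresponding integral over the tangent line. By \eqref{eqline}, $E^*_r[\gamma]\to\Psi(\gamma)$. Moreover $E_r^*[\gamma]\le C\|\gamma\|^2/r$, and $E_r^*[\varphi_\eps*\gamma]\le\min\{1,Cr/\eps\}^2E_r^*[\gamma]$ by \eqref{eqLP}. Integrate against $dr/r$.
\end{proof}

\section{Filling by glide}\label{secglide}

In this section we prove Theorem \ref{thglide}. We write $\mu$ as a sum of small square loops on all dyadic scales. The loops which cannot shrink by glide carry volume. They are gathered on coarser and coarser grids and merged on the way, which keeps their total perimeter small. A related multiscale decomposition is used for horizontal fillings in Carnot groups in \cite{You}.

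A linear change of variables, applied both to positions and to Burgers vectors, maps glides to glides. We may therefore assume that $\calL=\Z^3$, and also that $0\in\Omega$. We say that one dislocation is \emph{moved} to another at \emph{cost} $c$ if their difference is the curl of a glide of mass at most $c$. A \emph{tile} of side $s$ at $x$ is the positively oriented boundary of $x+[0,s]^2\times\{0\}$, with Burgers vector $\pm e_3$. Its volume is $\pm s^2$.

\begin{lemma}\label{lemmoves}
There is a universal constant $C$ such that for $s\le h$ the following moves are possible, by glides supported within distance $Ch$ of the initial loop.

(a) A tile of side $s$ can be translated by any $z\in B_h$ at cost $Csh$.

(b) Four equal tiles of side $s$ at $x$ can be moved to one tile of side $2s$ at $x$ at cost $Cs^2$.

(c) The boundary of an axis-parallel square of side $s$, with Burgers vector $\pm e_i$, can be moved to zero or to a tile of side $s$ at cost $Cs^2$.
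\end{lemma}
\begin{proof}
Consider the boundary of a square, with Burgers vector $b$. First, $b$ can be changed to $b'$ at cost $|b-b'|s^2$ if $b-b'$ is parallel to the square. Second, the points of the loop can be displaced parallel to $b$, since $b$ is tangent to the swept surface.

For (a), write $z$ as a linear combination of $e_3$, $e_3+e_1$ and $e_3+e_2$. The first operation switches among these three Burgers vectors, and the second translates along each of them. For (b), translate three of the four tiles. In (c), the loop can be moved to zero if $e_i$ is parallel to the square, and it is already a tile if $e_i=e_3$ is normal to it. Suppose that $e_i=e_1$ is the normal, so that the edges are $se_2$ and $se_3$. Change the Burgers vector to $e_1+e_3$, and project the loop along this vector onto a horizontal plane through a vertex. The edges become $se_2$ and $-se_1$. Then change the Burgers vector to $e_3$. The case $e_i=e_2$ is analogous.
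\end{proof}

\begin{proof}[Proof of Theorem \ref{thglide}]
Let $m:=\|\mu\|>0$ and $A:=\Area(\mu)$, so that $0<A\le Cm$. Set
\[
 \Omega_j:=(1-2^{-j-1})\overline\Omega,\qquad h_j:=2^{-j}h_0\qquad(j\ge0).
\]
Every object constructed at level $j$ below lies within distance $C_*h_j$ of $\Omega_j$, with $C_*$ universal. By convexity we can fix $h_0$ so small that all these neighborhoods are contained in $\Omega$.

\emph{Step 1. Decomposition.} We use two forms of the deformation theorem for the grid $h\Z^3$. A dislocation $\nu$ equals $\nu'+\curl S$, where $\nu'$ is carried by the edges, $\|\nu'\|\le C\|\nu\|$ and $\|S\|\le Ch\|\nu\|$. If the curl of a slip $S$ is carried by the edges, there is a slip $S'$ carried by the faces with the same curl and $\|S'\|\le C\|S\|$. In both cases supports grow by at most a universal multiple of $h$.

Let $j_0\ge1$ be the first index with $h_{j_0}m\le A$. Then $A\le Ch_{j_0}m$. For $j<j_0$ let $\mu_j:=0$ and $S_j:=0$. For $j\ge j_0$ dilate $\mu$ by the factor $1-2^{-j-1}$ and deform the result onto the grid $h_j\Z^3$. This gives $\mu_j$ with $\|\mu_j\|\le Cm$ and $\Area(\mu_j-\mu)\le Ch_jm$.

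For $j>j_0$, the two deformations and the radial homotopy between the two dilations fill $\mu_j-\mu_{j-1}$ with mass $Ch_jm$. For $j=j_0$, take a filling of $\mu$ of mass at most $2A$, project it onto $\overline\Omega$, dilate it, and add the deformation. Deforming these fillings, we obtain slips $S_j$ on the faces of $h_j\Z^3$ with
\begin{equation}\label{eqak}
 \curl S_j=\mu_j-\mu_{j-1},\qquad\sum_{i\ge k}\|S_i\|\le Ca_k,\qquad a_k:=\min\{A,h_km\}.
\end{equation}
Fix $J\ge j_0$. The volume $\Vol(\mu_J)$ is an integer multiple of $h_J^2$, of modulus at most $Ch_Jm$. We add to $S_J$ a multiple of one horizontal face at the origin, with Burgers vector $e_3$, so that $\Vol(\mu_J)=0$. All the above bounds for the levels $j\le J$ remain valid, and $\mu_J=\sum_{j\le J}\curl S_j$.

\emph{Step 2. Transport.} Let $Z_j$ be a maximal $h_j$-separated subset of $\Omega_j$, so that $\#Z_j\le C8^j$, and let $Z_{-1}:=\{0\}$. We run through the levels $j=J,J-1,\dots,0$. At the start of level $j$ we have a collection of tiles of dyadic sides at most $h_j$. They sit at points of $Z_j$, and at each point there are at most three tiles of each side less than $h_j$. For $j=J$ the collection is empty. We perform three operations.
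\begin{enumerate}
\item Split $S_j$ into at most $C\|S_j\|/h_j^2$ faces with Burgers vectors $\pm e_i$, and apply Lemma \ref{lemmoves}(c) to their boundaries.
\item Translate every tile to a point of $Z_{j-1}$ at distance at most $Ch_j$. To do so, go to the nearest point of $\Omega_j$ and then follow a segment in $\Omega_j$, in boundedly many steps of length at most $h_j$.
\item At each point cancel opposite tiles, and merge four equal tiles of side at most $h_j$ into one, for as long as possible.
\end{enumerate}
This restores the stated properties for the next level.

After level $0$ all tiles sit at the origin, and their total volume is $\Vol(\mu_J)=0$. Tiles of equal side have equal sign, and there are at most three of each side other than $2h_0$. If the smallest side present were less than $2h_0$, the number of tiles of that side would have to be divisible by four, which is impossible. So only the side $2h_0$ can occur, and then no tile is left at all. We have moved $\mu_J$ to zero, by a glide $q_J$ supported in $\Omega$.

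\emph{Step 3. Cost.} Let $\Pi_j$ be the sum of the sides of all tiles after the first operation of level $j$. The first two operations cost $Ca_j+Ch_j\Pi_j$. Merging four tiles of side $s$ costs at most $Ch_js$ and lowers the sum of the sides by $2s$, so the third operation costs at most $Ch_j\Pi_j$.

A tile of side $h_k$ descends from the slips $S_i$ with $i\ge k$, and merging preserves area. By \eqref{eqak} there are at most $Ca_k/h_k^2$ such tiles. For $k>j$ there are also at most $C8^j$. Hence
\[
 \Pi_j\le C\frac{a_j}{h_j}+C\sum_{k>j}\min\Bigl\{m,\frac A{h_k},8^jh_k\Bigr\}
 \le C\frac{a_j}{h_j}+Cm^{1/2}\sum_{k}\min\Bigl\{\frac A{h_k},8^jh_k\Bigr\}^{1/2}.
\]
The last sum is bounded by two geometric series and is at most $C(8^jA)^{1/4}$. Using $a_j\le(Ah_jm)^{1/2}$ we obtain
\[
 \|q_J\|\le C\sum_{j\ge0}\bigl(2^{-j/2}m^{1/2}A^{1/2}+2^{-j/4}m^{1/2}A^{1/4}\bigr)\le Cm^{1/2}(A^{1/2}+A^{1/4}).
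\]
Finally, $\|\curl q_J\|\le Cm$ and $\curl q_J\weakto\mu$ as $J\to\infty$. By the compactness theorem a subsequence of $q_J$ converges weakly to a slip $q$. It is trace-free and has the required properties.
\end{proof}

\begin{corollary}\label{corglide}
Let $N_n\ge1$, and let $\nu_n$ be dislocations supported in $\overline\Omega$ with $\Vol(\nu_n)=0$, $\|\nu_n\|\le CN_n$ and $\nu_n/N_n\weakto0$. Then $\nu_n=\curl q_n$ for glides $q_n$ supported in $\overline\Omega$ with $\|q_n\|=o(N_n)$.
\end{corollary}
\begin{proof}
For fixed $\rho$ we have $\|\varphi_\rho*\nu_n\|_{L^1}=o(N_n)$. Lemma \ref{lemgrid} and \eqref{eqsmall} give $\Area(\nu_n)\le C(h+\rho/h)N_n+o(N_n)$ for $\rho\le h\le1$. Taking $\rho=h^2$ and $h$ small shows that $\Area(\nu_n)=o(N_n)$. Now apply Theorem \ref{thglide}.
\end{proof}

\section{Compactness and annihilation}\label{seccpt}

Let $\ell>0$. For states of bounded energy, the core energy only gives $\|\mu\|\le CN^2$, whereas Corollary \ref{corglide} requires mass of order $N$. The excess can be removed by sweeping a very small area. To state this we divide the scales between $\eps$ and $1$ into blocks,
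\[
 j_*:=\lceil(\ln L)^2\rceil,\qquad J:=L/j_*,\qquad r_j:=\eps e^{jJ}\quad(0\le j\le j_*),
\]
and define the mean energy per scale
\[
 Q_\eps[\mu]:=\frac1L\int_{r_1}^{r_{j_*-1}}E_r^*[\mu]\,\frac{dr}r .
\]
Since $r_1/\eps\to\infty$, we have $\hat\varphi(\eps k)\to1$ uniformly on the frequencies which contribute to $Q_\eps$. Since also $r_{j_*-1}\to0$, \eqref{eqLP} gives, for each fixed $s>0$ and small $\eps$,
\begin{equation}\label{eqsplit}
 \int W(\varphi_\eps*e[\mu])\,dx\ge(1-o(1))\,L\,Q_\eps[\mu]+\int_s^\infty E_r^*[\varphi_\eps*\mu]\,\frac{dr}r .
\end{equation}
The unit ball of the norm dual to $g$ is
\[
 K:=\{A\in\R^{3\times3}:A\cdot(b\otimes\xi)\le\psi(b,\xi)\text{ for all }b\in\calL,\ \xi\in S^2\}.
\]

\begin{proposition}\label{propcoarse}
Let $\eps$ be small and let $\mu$ be a dislocation with $\|\mu\|\le L^3$. Then there is a dislocation $\nu$ with
\begin{equation}\label{eqcoarse}
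 \|\nu\|\le C(1+Q_\eps[\mu]),\qquad\Area(\mu-\nu)\le L^{-10}.
\end{equation}
Moreover, for every Lipschitz map $\Phi:\R^3\to K$,
\begin{equation}\label{eqdual}
 \langle\mu,\Phi\rangle\le(1+o(1))\,Q_\eps[\mu]+o(1)+L^{-10}\Lip(\Phi),
\end{equation}
where $o(1)\to0$ as $\eps\to0$, uniformly in $\mu$ and $\Phi$.
\end{proposition}

The proof is given in Section \ref{seclower} and uses only Section \ref{secprel}. Together with Theorem \ref{thglide}, the proposition shows that statistically stored dislocations can be annihilated at no cost in the limit.

\begin{proposition}\label{properase}
Assume $\ell>0$. Let $\mu_\eps$ be dislocations supported in $\overline\Omega$ with $\Vol(\mu_\eps)=0$, $E_\eps[\mu_\eps]\le CN^2$ and $\mu_\eps/N\to0$ in distributions. Then there are $w_\eps\in X_\eps$ with $N\curl w_\eps=\mu_\eps$ and $\|w_\eps\|\to0$.
\end{proposition}
\begin{proof}
Here $N$ and $L$ are comparable, so $\|\mu_\eps\|\le CL^2$, and $Q_\eps[\mu_\eps]\le CN$ by \eqref{eqsplit}. Let $\nu_\eps$ be given by Proposition \ref{propcoarse}. We push it forward by the nearest-point projection onto $\overline\Omega$, which is $1$-Lipschitz and leaves $\mu_\eps$ unchanged. Then $|\Vol(\nu_\eps)|\le L^{-10}$. After adding one square loop of area at most $CL^{-10}$ we have
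\[
 \Vol(\nu_\eps)=0,\qquad\|\nu_\eps\|\le CN,\qquad\Area(\mu_\eps-\nu_\eps)\le CL^{-10}.
\]
In particular $\nu_\eps/N\weakto0$. By Corollary \ref{corglide}, $\nu_\eps$ is the curl of a glide of mass $o(N)$. By Theorem \ref{thglide}, $\mu_\eps-\nu_\eps$ is the curl of a glide of mass at most $CL\cdot L^{-5/2}$. Add the two and divide by $N$.
\end{proof}

\section{Upper bound}\label{secupper}

We need sequences which are optimal for the energy and for the dissipation at the same time. We construct one sequence for each purpose and reconcile the two by Proposition \ref{properase}.

\begin{proposition}\label{propupper}
For every $d\in X_0$ with $F_0[d]<\infty$ there are $d_\eps\in X_\eps$ with $d_\eps\weakto d$,
\[
 \limsup_{\eps\to0}F_\eps[d_\eps]\le F_0[d]\qquad\text{and}\qquad\limsup_{\eps\to0}R(d_\eps)\le R(d).
\]
\end{proposition}

Both sequences consist of translated copies of a fixed polyhedral configuration. As in \cite{CGM}, their interaction is controlled by averaging over the translations.

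\begin{lemma}\label{lemrandom}
Let $\gamma$ be a polyhedral dislocation, $n\in\N$ and $r>0$. There are points $y_i=y_i^\eps\in B_r$, $1\le i\le N/n$, such that $N^{-1}\sum_i\delta_{y_i}\weakto\varphi_r/n$ and
\[
 \limsup_{\eps\to0}\frac1{N^2}E_\eps\Bigl[\sum_i\gamma(\cdot-y_i)\Bigr]\le\int W\bigl(e[\varphi_r*\gamma/n]\bigr)\,dx+\frac\ell n\Psi(\gamma).
\]
\end{lemma}
\begin{proof}
Let $\mu$ be a sum of $m$ independent random translates of $\gamma$ or $-\gamma$. The elastic energy is a quadratic form which decreases under mollification, and variances of independent variables add up. By Lemma \ref{lemone},
\begin{equation}\label{eqvar}
 \mathbb E\,E_\eps[\mu]\le\int W(e[\mathbb E\mu])\,dx+m\bigl(L\Psi(\gamma)+o(L)\bigr).
\end{equation}
Take the $y_i$ independent with density $\varphi_r$. Then the asserted bound holds in the mean. By Markov's inequality it holds, up to any fixed $\delta>0$, with probability bounded away from zero. The empirical measures converge in probability. Choose a realization with both properties, and let $\delta\to0$ slowly.
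\end{proof}

The next lemma is a variant, with compact support and zero volume, of the construction in \cite{FG}.

\begin{lemma}\label{lemnet}
Let $d\in X_0$ be smooth with compact support in $\Omega$, let $\mu:=\curl d$, and let $\delta>0$. There are polyhedral dislocations $\gamma_n$, supported in a fixed compact subset of $\Omega$, with
\[
 \Vol(\gamma_n)=0,\qquad\gamma_n/n\weakto\mu,\qquad\limsup_{n\to\infty}\Psi(\gamma_n)/n\le\int g(\mu)\,dx+\delta .
\]
\end{lemma}
\begin{proof}
We first write $\mu$ as a finite sum $\sum_i\lambda_i\,b_i\otimes\xi_i$, with $0\le\lambda_i\in C_c^\infty(\Omega)$, $b_i\in\calL$, $\xi_i\in S^2$ and
\[
 \sum_i\psi(b_i,\xi_i)\int\lambda_i\,dx\le\int g(\mu)\,dx+\delta .
\]
To this end take a fine partition of unity $\zeta_j$ and points $x_j\in\supp\zeta_j$, and apply \eqref{eqg} to each $\mu(x_j)$. The remainder $\mu-\sum_j\zeta_j\mu(x_j)$ is uniformly small. Expand it in a fixed basis of matrices $b\otimes\xi$, and write each coefficient as a difference of two small nonnegative functions.

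The measure $\lambda_i\,dx$ is the integral over $(y,s)\in\xi_i^\perp\times(0,\infty)$ of the length measure on $\{\lambda_i>s\}\cap(y+\R\xi_i)$. Only a bounded set of parameters contributes. By the coarea formula, the number of endpoints of these sets has integral $\int|\partial_{\xi_i}\lambda_i|\,dx<\infty$. We sample the parameters independently, $n$ times per unit measure, and give the resulting segments the direction $\xi_i$ and the Burgers vector $b_i$. Almost surely no two segments overlap. By the law of large numbers their sum $\gamma_n'$ has $O(n)$ endpoints, satisfies $\gamma_n'/n\weakto\mu$, and obeys the required bound on $\Psi$.

The measures $\Div\gamma_n'/n$ are bounded and converge weakly to $\Div\mu=0$, so their Kantorovich norms tend to zero. Each coordinate of $\Div\gamma_n'$ in a basis of $\calL$ is a difference of two sums of equally many unit Dirac masses. An optimal matching joins them by segments of total length $o(n)$. We add these segments, slightly bent to avoid overlaps, and obtain a dislocation. Its volume $v_n$ is $o(n)$, because $\tr d=0$. We cancel it by adding $O(1+|v_n|)$ disjoint square loops of bounded size and fixed Burgers vector. Both corrections contribute $o(n)$ to $\Psi$.
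\end{proof}

\begin{proof}[Proof of Proposition \ref{propupper}]
Dilations about a point of $\Omega$ change $F_0[d]$ and $R(d)$ continuously. By a diagonal argument we may assume that $d$ has compact support in $\Omega$.

\emph{Step 1. Optimal dissipation.} Approximate $d$ by finite sums of Dirac masses, and decompose their weights optimally into slip systems. Replace each term $\gamma\,b_\alpha\otimes n_\alpha\,\delta_x$ by a small square with normal $n_\alpha$ and rational weight. In this way we find polyhedral glides $P_k$, supported in a fixed compact subset of $\Omega$, and integers $n_k$, with $P_k/n_k\weakto d$ and $\limsup R(P_k)/n_k\le R(d)$. For small fixed $r$ we have $\varphi_r*P_k/n_k\to\varphi_r*d$ in $C_c^\infty(\Omega)$, and $F_0[\varphi_r*d]\le F_0[d]$ by convexity.

Hence, given $\delta>0$, there is $d'=\varphi_r*P/n$, as close to $d$ in the weak topology as we wish, with
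\[
 F_0[d']\le F_0[d]+\delta,\qquad R(P)/n\le R(d)+\delta .
\]
Apply Lemma \ref{lemrandom} to $\curl P$ and set $d'_\eps:=N^{-1}\sum_iP(\cdot-y_i)\in X_\eps$. Then $d'_\eps\weakto d'$, $R(d_\eps')\le R(d)+\delta$, and $F_\eps[d_\eps']$ is bounded. If $\ell=0$, then $\limsup F_\eps[d'_\eps]\le F_0[d']$, and a diagonal argument finishes the proof.

\emph{Step 2. Optimal energy.} Let $\ell>0$. Apply Lemma \ref{lemnet} to $d'$, and Lemma \ref{lemrandom} to each $\gamma_n$. We let $\eps\to0$, then $n\to\infty$, and then send the parameters $r$ and $\delta$ of these two lemmas to zero. A diagonal sequence consists of dislocations $\mu_\eps$ in $\Omega$ with
\[
 \Vol(\mu_\eps)=0,\qquad\mu_\eps/N\weakto\curl d',\qquad\limsup_{\eps\to0}N^{-2}E_\eps[\mu_\eps]\le F_0[d'].
\]
Since $E_\eps[\mu-\mu']\le2E_\eps[\mu]+2E_\eps[\mu']$, Proposition \ref{properase} applies to $\mu_\eps-N\curl d_\eps'$. It yields $w_\eps\in X_\eps$ with $\|w_\eps\|\to0$ and $N\curl(d'_\eps+w_\eps)=\mu_\eps$. The sequence $d_\eps'+w_\eps$ converges to $d'$, has the energy of $\mu_\eps$, and has asymptotically the dissipation of $d_\eps'$. A last diagonal argument concludes the proof.
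\end{proof}

\section{Lower bound}\label{seclower}

\begin{proposition}\label{proplower}
Let $p_\eps\in X_\eps$ satisfy $p_\eps\weakto p$ and $F_\eps[p_\eps]\le C$. Then $e_\eps[p_\eps]\to e_0[p]$ weakly in $L^2$, and $F_0[p]\le\liminf F_\eps[p_\eps]$.
\end{proposition}
\begin{proof}
The Fourier transforms of $p_\eps$ are bounded and converge pointwise. This identifies the weak limit of the strains and settles the case $\ell=0$. For $\ell>0$ apply \eqref{eqsplit} and \eqref{eqdual} to $N\curl p_\eps$, and use Fatou's lemma in \eqref{eqLP}. For all $s>0$ and $\Phi\in C_c^\infty(\R^3;K)$ this gives
\[
 \liminf_{\eps\to0}F_\eps[p_\eps]\ge\ell\,\langle\curl p,\Phi\rangle+\int_s^\infty E_r^*[\curl p]\,\frac{dr}r .
\]
Take the supremum over $\Phi$ and $s$.
\end{proof}

We still have to prove Proposition \ref{propcoarse}. As in \cite{CGM11,CGM}, we select scales on which coarse-graining loses little mass. Instead of mollifying, we coarse-grain by minimizing the mass among nearby dislocations. The minimizer can be compared with cones, and the classical monotonicity argument shows that it looks like a single straight line at most points and scales. Flatness is measured by the following version of Jones' numbers \cite{Jon}, in which the infimum runs over straight lines $\Lambda$:
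\[
 \beta_\nu(x,s):=\inf_\Lambda\int_{B_s(x)}\frac{\dist(y,\Lambda)}s\,d|\nu|(y),\qquad
 \calB_\nu(s):=\frac1{s^3}\int_{\R^3}\beta_\nu(x,s)\,dx .
\]
We first treat flat dislocations at one scale. For symmetric $A$ let $W_D(A):=\min\{W(A),D|A|\}$. This function is Lipschitz continuous.

\begin{lemma}\label{lemflat}
There is $D>0$ with the following property. For every $\delta\in(0,1)$ there are $H\ge1$ and $C_\delta$ such that, for all dislocations $\nu$ and all $r>0$,
\[
 \int g(\varphi_r*\nu)\,dx\le\frac1{r^2}\int W_D(r\,\Theta_r*\nu)\,dx+C\delta\|\nu\|+C_\delta\calB_\nu(Hr).
\]
\end{lemma}
\begin{proof}
By scaling we may take $r=1$. Write $\nu_{b,\Lambda}:=b\otimes\xi\,\calH^1\LL\Lambda$ for a line $\Lambda$ with direction $\xi$. We choose $D$ so that
\begin{equation}\label{eqWD}
 \int_{\xi^\perp}W_D(\Theta*\nu_{b,\Lambda})\,d\calH^2\ge g(b\otimes\xi)\quad\text{for all }b\in\calL .
\end{equation}
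Given $b_0>0$, take $D$ so large that $W_D=W$ on the values of $\Theta*\nu_{b,\Lambda}$ for all real $b$ with $|b|\le b_0$. For lattice vectors in this range \eqref{eqWD} follows from \eqref{eqline}. For $|b|>b_0$ we use $W_D(\lambda A)\ge\lambda W_D(A)$ for $\lambda\ge1$, which bounds the integral from below by $cb_0|b|$. This exceeds $g(b\otimes\xi)$ if $b_0$ is large.

Choose a smooth kernel $\Theta'$ supported in $B_{\rho_0}$, $\rho_0\ge1$, with $\|\Theta-\Theta'\|_{L^1}\le\delta$. Let $H:=4\rho_0/\delta$, $\zeta(x):=(1-4|x|/H)_+$, and
\[
 I(\nu):=\int\zeta\,\bigl[g(\varphi*\nu)-W_D(\Theta'*\nu)\bigr]dx .
\]
This quantity depends only on the restriction of $\nu$ to $B_{H/2}$. We claim that
\begin{equation}\label{eqlocal}
 I(\nu)\le C_1\delta\,|\nu|(B_H)+C_\delta\,\beta_\nu(0,H),
\end{equation}
with $C_1$ independent of $\delta$. The lemma follows by applying \eqref{eqlocal} to all translates of $\nu$, integrating, dividing by $\int\zeta=cH^3$, and replacing $\Theta'$ by $\Theta$.

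Consider first $\nu=\nu_{b,\Lambda}$ with $b\in\calL$, where we may assume that $\Lambda$ meets $B_{H/2}$. The bracket in $I$ is constant along $\Lambda$ and supported within distance $\rho_0$ of it. On a cross-section its $L^1$ norm is at most $C|b|$, and its integral is at most $C\delta|b|$ by \eqref{eqWD}. Since $\rho_0\Lip(\zeta)=\delta$, we get $I(\nu)\le C\delta|b|H\le C_0\delta|\nu|(B_H)$.

Suppose now that \eqref{eqlocal} fails with $C_1=C_0+1$ and $C_\delta=n$ for dislocations $\nu_n$, and let $V_n:=|\nu_n|(B_H)>0$. Since $I(\nu_n)\le CV_n$, we have $\beta_{\nu_n}(0,H)=o(V_n)$. Along a subsequence, $\nu_n/V_n$ converges weakly in the interior of $B_H$ to a divergence-free measure of mass at most one, supported on a line $\Lambda$. Such a measure has the form $\nu_{b,\Lambda}$ with $b\in\R^3$. If $\Lambda$ misses $B_{H/2}$, then $I(\nu_n)=o(V_n)$, a contradiction.

Otherwise, consider the flux functions $f_n$ of $\nu_n$ for a square of side $H/8$ orthogonal to $\Lambda$. By \eqref{eqflux}, $f_n/V_n$ is bounded in $BV$ on a small ball around a point of $\Lambda\cap B_{H/2}$, and hence converges there to $b$ in $L^1$. Since $f_n$ takes values in $\calL$, there are $b_n\in\calL$ with $b_n/V_n\to b$. Thus $(\nu_n-\nu_{b_n,\Lambda})/V_n\weakto0$ in the interior of $B_H$. As $g$ and $W_D$ are Lipschitz,
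\[
 I(\nu_n)\le I(\nu_{b_n,\Lambda})+o(V_n)\le C_0\delta V_n+o(V_n),
\]
which is again a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcoarse}]
All terms $o(\cdot)$ below are uniform in $\mu$. Set
\[
 \omega:=(\ln L)^{-1/2},\qquad\eta_j:=L^{-20(j_*+1-j)} .
\]
We shall use that $\ln(1/\eta_j)\le C(\ln L)^3=o(J)$.

\emph{Step 1. Choice of the scales.} Let $\mathcal A_j$ be the set of dislocations $\mu-\sum_i\gamma_i$, where the $\gamma_i$ are finitely many dislocations, each supported in a ball $B_{\rho_i}(x_i)$, with
\[
 \sum_i\|\gamma_i\|\le jL^4,\qquad\sum_{i:\,\rho_i>r_j}\rho_i\le\eta_j .
\]
These sets increase with $j$, so $m_j:=\inf_{\mathcal A_j}\|\cdot\|\le L^3$ decreases. The inequality $m_j+1\le(1+\omega)(m_{j+1}+1)$ therefore fails for at most $C\omega^{-1}\ln L=o(j_*)$ indices. We can thus fix $j\in\{1,\dots,j_*-2\}$ for which it holds and
\begin{equation}\label{eqgoodj}
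 \frac1J\int_{r_j}^{r_{j+1}}E_r^*[\mu]\,\frac{dr}r\le(1+o(1))\,Q_\eps[\mu].
\end{equation}
Choose $\nu=\mu-\sum_i\gamma_i\in\mathcal A_j$ with $\|\nu\|\le m_j+\omega$, and let $M:=\|\nu\|+1\le2L^3$. All $\rho_i$ are at most $L^{-20}$, so
\begin{equation}\label{eqclose}
 \sum_i\rho_i\|\gamma_i\|\le L^{-15}.
\end{equation}
By \eqref{eqsmall} this gives the second bound in \eqref{eqcoarse}. Since $m_{j+1}\ge\|\nu\|-2\omega M$, the dislocation $\nu$ is almost minimal in the following sense.
\begin{itemize}
\item[$(*)$] Subtract from $\nu$ finitely many dislocations supported in balls. Assume that their masses add up to at most $L^4$, and that the radii larger than $r_{j+1}$ add up to at most $\eta_{j+1}/2$. Then the mass decreases by at most $2\omega M$.
\end{itemize}
Let $V(y,\rho):=|\nu|(B_\rho(y))$, and let $n(y,\rho)$ be the mass of the slice of $\nu$ on $\partial B_\rho(y)$. For almost every $\rho$ we can replace $\nu$ in $B_\rho(y)$ by the cone over this slice, which has mass at most $\rho\,n(y,\rho)$. Let $\alpha(y,z)$ be the angle between $z-y$ and the tangent line $\Lambda_z$ of $\nu$ at $z$. By the coarea formula, for Borel functions $f\ge0$,
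\begin{equation}\label{eqcoarea}
 \int_0^\infty f(\rho)\,n(y,\rho)\,d\rho=\int f(|z-y|)\,|\cos\alpha(y,z)|\,d|\nu|(z).
\end{equation}

\emph{Step 2. Small sets carry little mass.} We claim that
\begin{equation}\label{eqcontent}
 |\nu|(Z)\le3\omega M\quad\text{if $Z$ is a finite union of balls of total radius at most }L^{-5}\eta_{j+1}.
\end{equation}
Let $\lambda:=L^4/\eta_{j+1}$. Maximize $|\nu|(\bigcup_kB_{s_k}(y_k))-\lambda\sum_ks_k$ over families with at most as many balls as $Z$, and choose a maximizer with the fewest balls. The maximum $G$ is nonnegative, so $\sum s_k\le M/\lambda\le2\eta_{j+1}/L$. The balls are disjoint, since two intersecting balls can be merged without increasing the total radius, as in \cite{Jer,San}.

By maximality, $V(y_k,s_k+s)-V(y_k,s_k)\le\lambda s$ for small $s>0$. By \eqref{eqcoarea} there are slicing radii $s_k'\in(s_k,s_k+s)$ with $n(y_k,s_k')\le\lambda$. Replace $\nu$ by cones in the disjoint balls $B_{s'_k}(y_k)$, apply $(*)$, and let $s\to0$. This gives $G\le2\omega M$. Hence $|\nu|(Z)\le2\omega M+1/L$, which proves \eqref{eqcontent}.

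\emph{Step 3. Good points.} Call $y\in\supp\nu$ good if
\begin{equation}\label{eqgood}
 V(y,\rho)\le(1+\sqrt\omega)\,\rho\,n(y,\rho)\ \text{ for a.e. }\rho\le r_{j+1},\qquad V(y,r_{j+1})\le L^{10}r_{j+1}/\eta_{j+1}.
\end{equation}
A point which violates the first condition is the center of a ball of radius at most $r_{j+1}$ in which the cone saves the fraction $\sqrt\omega/2$ of the mass. By Besicovitch's theorem, finitely many disjoint such balls carry a fixed fraction of the outer measure of the set of these points. By $(*)$ this outer measure is at most $C\sqrt\omega M$.

Among the points which violate the second condition, take a maximal family of disjoint balls of radius $r_{j+1}$. The doubled balls cover these points and have total radius at most $2ML^{-10}\eta_{j+1}$, so \eqref{eqcontent} applies. Altogether there is a Borel set $Y$ of good points with $|\nu|(\R^3\setminus Y)=o(M)$.

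\emph{Step 4. Flatness.} Let $y\in Y$. By \eqref{eqgood} the slices around $y$ are nonzero for a.e.\ $\rho\le r_{j+1}$. They are lattice-valued, so $n(y,\rho)\ge c$ and $V(y,r_j)\ge cr_j$. On the annulus $U:=B_{r_{j+1}}(y)\setminus B_{r_j}(y)$ we obtain from \eqref{eqgood} and \eqref{eqcoarea}
\begin{gather*}
 \int_U\frac{d|\nu|(z)}{V(y,|z-y|)}\le\ln\frac{V(y,r_{j+1})}{V(y,r_j)}\le J+C(\ln L)^3,\\
 \int_U\frac{|\cos\alpha(y,z)|}{V(y,|z-y|)}\,d|\nu|(z)=\int_{r_j}^{r_{j+1}}\frac{n(y,\rho)}{V(y,\rho)}\,d\rho\ge\frac J{1+\sqrt\omega}.
\end{gather*}
The difference of the two integrals is therefore $o(J)$. Set
\[
 \Delta(y,s):=\frac1{s^2V(y,s)}\int_{B_s(y)}\dist^2(y,\Lambda_z)\,d|\nu|(z).
\]
We have $\dist(y,\Lambda_z)=|z-y|\sin\alpha$ and $\sin^2\alpha\le2(1-|\cos\alpha|)$. By Fubini's theorem and the monotonicity of $V$,
\begin{equation}\label{eqDelta}
 \int_{r_j}^{r_{j+1}}\Delta(y,s)\,\frac{ds}s\le\frac12+\int_U\frac{1-|\cos\alpha(y,z)|}{V(y,|z-y|)}\,d|\nu|(z)=o(J).
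\end{equation}

Let $B=B_s(x)$. Test $\beta_\nu(x,s)$ with the lines $\Lambda_z$, average over $z\in B$ with respect to $|\nu|$, and use the Cauchy--Schwarz inequality. This gives
\begin{align*}
 \beta_\nu(x,s)&\le2|\nu|(B\setminus Y)+\Bigl(\int_{B\cap Y}\int_B\frac{\dist^2(y,\Lambda_z)}{s^2}\,d|\nu|(z)\,d|\nu|(y)\Bigr)^{1/2}\\
 &\le2|\nu|(B\setminus Y)+2\Bigl(|\nu|(B_{3s}(x))\int_{B\cap Y}\Delta(y,2s)\,d|\nu|(y)\Bigr)^{1/2}.
\end{align*}
Integrating in $x$, we get $\calB_\nu(s)\le o(M)+C(M\int_Y\Delta(y,2s)\,d|\nu|)^{1/2}$. Let $\mathcal I:=[L^{10}r_j,r_{j+1}/L]$, which has measure $(1-o(1))J$ with respect to $dr/r$. By \eqref{eqDelta}, for every fixed $H\ge1$,
\begin{equation}\label{eqB}
 \frac1J\int_{\mathcal I}\calB_\nu(Hr)\,\frac{dr}r=o(M).
\end{equation}

\emph{Step 5. Comparison with $\mu$.} Fix $r\in\mathcal I$. Call an index $i$ from Step 1 large if $\rho_i>L^{-10}r$, which implies $\rho_i>r_j$. Let $Z'$ and $Z$ be the unions, over the large indices, of the balls around $x_i$ with radii $\rho_i+Lr$ and $\rho_i+2Lr$. The total radius of $Z$ is at most $3L^{11}\eta_j\le L^{-5}\eta_{j+1}$. The kernel $\Theta_r/r$ has $L^1$ norm at most $C$, and at most $CL^{-10}$ outside $B_{Lr}$. Using this, \eqref{eqsmall} for the remaining indices, and \eqref{eqcontent}, we find
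\begin{gather*}
 \frac1r\|\Theta_r*(\mu-\nu)\|_{L^1(\R^3\setminus Z')}\le CL^{-10}\sum_i\|\gamma_i\|=o(1),\\
 \frac1r\|\Theta_r*\nu\|_{L^1(Z')}\le C|\nu|(Z)+CL^{-10}M=o(M).
\end{gather*}
Since $W_D$ is Lipschitz and $W_D\le W$, it follows that
\begin{equation}\label{eqcomp}
 \frac1{r^2}\int W_D(r\,\Theta_r*\nu)\,dx\le E_r^*[\mu]+o(M).
\end{equation}

\emph{Step 6. Conclusion.} We average Lemma \ref{lemflat} over $\mathcal I$ and insert \eqref{eqgoodj}, \eqref{eqB} and \eqref{eqcomp}. Letting $\delta\to0$ slowly, we find $r\in\mathcal I$ with
\begin{equation}\label{eqalmost}
 \int g(\varphi_r*\nu)\,dx\le(1+o(1))\,Q_\eps[\mu]+o(M).
\end{equation}
Apply Lemma \ref{lemgrid} with $\rho=r$ and $h=C'r\le r_{j+1}$, where $C'$ is a large constant. The resulting $P$ satisfies $\|P\|\le C\|\varphi_r*\nu\|_{L^1}+\frac12\|\nu\|$, and $\|\nu\|\le\|P\|+2\omega M$ by $(*)$. Hence $M\le C+C\int g(\varphi_r*\nu)\,dx$. With \eqref{eqalmost} this yields $M\le C(1+Q_\eps[\mu])$, the first bound in \eqref{eqcoarse}.

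Finally, let $\Phi$ take values in $K$. By \eqref{eqsmall} and \eqref{eqclose},
\[
 \langle\mu,\Phi\rangle\le\langle\varphi_r*\nu,\Phi\rangle+(L^{-15}+rM)\Lip(\Phi)\le\int g(\varphi_r*\nu)\,dx+L^{-10}\Lip(\Phi),
\]
where we used $r\le e^{-J}$. Now \eqref{eqdual} follows from \eqref{eqalmost} and the bound on $M$.
\end{proof}

\section{Evolution}\label{secevol}

We follow the scheme of Mielke, Roub\'{\i}\v{c}ek and Stefanelli \cite{MRS}, in which stability passes to the limit by means of mutual recovery sequences. The dissipation is not weakly continuous, so such sequences are needed already for fixed $\eps$. We treat both parts of Theorem \ref{thmain} at once. Throughout this section, either $\eps_n=\eps_*>0$ for all $n$, or $\eps_n\to\eps_*=0$. We write $X_n,F_n,\calE_n,e_n$ and $X_*,F_*,\calE_*,e_*$ for the corresponding objects.

\begin{proposition}\label{propmutual}
Let $p_n\in X_n$ have bounded energy and satisfy $p_n\weakto p$. Then $p\in X_*$, $F_*[p]\le\liminf F_n[p_n]$, and $e_n[p_n]\to e_*[p]$ weakly in $L^2$. For every $q\in X_*$ of finite energy there are $q_n\in X_n$ of bounded energy with $q_n\weakto q$,
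\begin{equation}\label{eqmutual}
 \limsup_{n\to\infty}R(q_n-p_n)\le R(q-p),\qquad\limsup_{n\to\infty}\bigl(F_n[q_n]-F_n[p_n]\bigr)\le F_*[q]-F_*[p].
\end{equation}
If $\eps_*=0$ and $\ell>0$, then in addition $F_n[q_n]\to F_*[q]$.
\end{proposition}
\begin{proof}
The first assertion is Proposition \ref{proplower} if $\eps_*=0$. If $\eps_*>0$ it follows from the compactness theorem, since the core energy bounds $\|\curl p_n\|$.

\emph{Fixed $\eps_*>0$.} Corollary \ref{corglide}, with $N_n=N$, gives $w_n\in X_*$ with $\curl w_n=\curl(p-p_n)$ and $\|w_n\|\to0$. Let $q_n:=p_n+(q-p)+w_n$. Then $\curl q_n=\curl q$, so $F_*[q_n]=F_*[q]$, and \eqref{eqmutual} follows.

\emph{The case $\eps_*=0$, $\ell>0$.} Let $d_n$ and $\tilde q_n$ be the sequences of Proposition \ref{propupper} for $q-p$ and for $q$. The states $\tilde q_n-p_n-d_n\in X_n$ have bounded energy and converge weakly to zero. By Proposition \ref{properase} there are $w_n\in X_n$ with the same curl and $\|w_n\|\to0$. Let $q_n:=p_n+d_n+w_n$. Then $q_n\weakto q$, the first bound in \eqref{eqmutual} holds, and $F_n[q_n]=F_n[\tilde q_n]\to F_*[q]$.

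\emph{The case $\eps_*=\ell=0$.} Let $d_n$ be as before and $q_n:=p_n+d_n$. Since $\limsup F_n[d_n]\le\int W(e_*[q-p])\,dx$, the strains $e_n[d_n]$ converge strongly in $L^2$. Expanding the square gives
\[
 F_n[q_n]-F_n[p_n]\le F_n[d_n]+\int\C e_n[p_n]\cdot e_n[d_n]\,dx ,
\]
and the right-hand side converges to $F_*[q]-F_*[p]$.
\end{proof}

For $h\ge0$, call a map $p:[0,T]\to X_\eps$ of bounded energy an \emph{$h$-solution} if ``$\le$'' holds in \eqref{eqEB} for all $t$, and each $p(t)$ is stable at some time $t'$ with $|t'-t|\le h$. Quasistatic evolutions are $0$-solutions.

For $\eps>0$, $h>0$ and a stable initial state, $h$-solutions exist. Indeed, take a partition $(t_i)$ of $[0,T]$ with fineness at most $h$, and let $p^i$ minimize $\calE_\eps(t_i,\cdot)+R(\cdot-p^{i-1})$ on $X_\eps$. Minimizers exist by the compactness theorem, because the dissipation bounds $\|p\|$ and the core energy bounds $\|\curl p\|$. By the triangle inequality $p^i$ is stable at time $t_i$. Comparing $p^i$ with $p^{i-1}$ and summing gives the energy inequality for the map which equals $p^i$ on $[t_i,t_{i+1})$.

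\begin{proof}[Proof of Theorem \ref{thmain}]
Let $p_n$ be $h_n$-solutions for $\calE_n$, with $h_n\to0$. In part (i) they are the incremental solutions with $p_n(0)=p^0$, and in part (ii) they are the given evolutions.

\emph{Initial energy.} Testing the stability of $p_n(0)$ with $q=0$ shows that $F_n[p_n(0)]$ is bounded. We claim that it converges to $F_*[p^0]$. This is trivial in part (i) and is assumed if $\ell=0$. In the remaining case, test with the sequence $q_n$ of Proposition \ref{propmutual} for $q=p^0$. Then $R(q_n-p_n(0))\to0$ and both load terms have the same limit, so $\limsup F_n[p_n(0)]\le F_*[p^0]$. The lower bound gives the converse inequality.

\emph{Compactness.} Let $S_n:=\sup_tF_n[p_n(t)]$. The energy inequality gives $F_n[p_n(t)]+\Diss(p_n;t)\le C+CS_n^{1/2}$. Hence the energies, the dissipations and the masses $\|p_n(t)\|$ are uniformly bounded. By Helly's theorem a subsequence satisfies $p_n(t)\weakto p(t)$ for all $t$, and $\Diss(p;t)\le\liminf\Diss(p_n;t)$. By Proposition \ref{propmutual} the strains converge weakly for each $t$. By dominated convergence, the right-hand side of \eqref{eqEB} for $p_n$ converges to the one for $p$. Therefore $p$ satisfies \eqref{eqEB} with ``$\le$''.

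\emph{Stability.} Given $t$ and $q\in X_*$ of finite energy, test the stability of $p_n(t)$ with the sequence $q_n$ of Proposition \ref{propmutual}. The load terms converge, so \eqref{eqmutual} yields $0\le\calE_*(t,q)-\calE_*(t,p(t))+R(q-p(t))$.

\emph{Energy balance.} For a partition $(t_i)$ of $[0,t]$, test the stability of $p(t_{i-1})$ with $p(t_i)$ and sum over $i$. This gives
\[
 \calE_*(t,p(t))+\Diss(p;t)\ge\calE_*(0,p^0)+\sum_i\int_{t_{i-1}}^{t_i}\!\int\dot\sigma(s)\cdot e_*[p(t_i)]\,dx\,ds .
\]
Since $p$ has bounded variation, $s\mapsto e_*[p(s)]$ is weakly continuous outside a countable set. Refining the partition, we obtain ``$\ge$'' in \eqref{eqEB}. Thus $p$ is a quasistatic evolution.

It follows that $\limsup(F_n[p_n(t)]+\Diss(p_n;t))\le F_*[p(t)]+\Diss(p;t)$. Both terms are lower semicontinuous, so both converge. If $\eps_*=\ell=0$, convergence of the energies implies strong convergence of the strains.
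\end{proof}

The proof also covers Remark \ref{remlocal}. If stability is known only for $R(q-p)\le\delta_0$, it shows that $p(t)$ is stable among all $q$ with $R(q-p(t))<\delta_0$. Since $\calE_0(t,\cdot)$ and $R$ are convex, $p(t)$ is then globally stable.

\section{Memory in single slip}\label{secsingle}

Finally we show that the conclusion of Theorem \ref{thmain} depends on the presence of several slip systems. We keep the energy \eqref{eqE}, but allow only one system. Two crystals with the same macroscopic plastic strain can then respond differently to the same load.

Let $\calL=\Z^3$, $N=L$ and $W(A)=4\pi|\sym A|^2$, so that \eqref{eqpsi} gives $\psi(b,\xi)=|b|^2$. Assume that $\Omega$ contains the cylinder $\{|x'|\le1,\ 0\le x_3\le1\}$, where $x'=(x_1,x_2)$. Restrict $X_\eps$ to the states $p=e_1\otimes e_3\,\theta$, with $\theta$ a scalar measure, and let $R(p):=5\|p\|$. For $t\in[0,5]$ let $\sigma(t):=t\sigma_0$, where $\sigma_0\in C_c^\infty$ is symmetric, divergence-free, and equal to $e_1\otimes e_3+e_3\otimes e_1$ near $\overline\Omega$. Such a field is obtained by cutting off the Airy function $-x_1x_3$. For small $\eps$ we have $\calE_\eps(t,p)=F_\eps[p]-t\,\theta(\overline\Omega)$. As in Section \ref{secevol}, $h$-solutions exist for all $h>0$.

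\begin{proposition}\label{propsingle}
In this setting $p_\eps\equiv0$ is a quasistatic evolution. However, there are states $p^0_\eps\weakto0$, stable at time $0$, such that no sequence of $h_\eps$-solutions with $p_\eps(0)=p^0_\eps$ and $h_\eps\to0$ satisfies $p_\eps(t)\weakto0$ for all $t\in[0,5]$.
\end{proposition}
\begin{proof}
The first assertion holds because $t\,\theta(\overline\Omega)\le5\|p\|$. For the second, let $D_y:=e_1\otimes e_3\,\calH^2\LL\{|x'|<1,\ x_3=y\}$, so that $\Psi(\curl D_y)=2\pi$. Let $y_i^\pm$, $1\le i\le N$, be independent and uniformly distributed in $[0,1]$. For $a\in(0,1)$ set
\[
 \bar p_\eps:=\frac1N\sum_{i\le N}(D_{y_i^+}-D_{y_i^-}),\qquad\hat p_\eps:=\bar p_\eps+\frac1N\sum_{i\le aN}D_{y_i^-}.
\]
By \eqref{eqvar}, $\mathbb E F_\eps[\bar p_\eps]\le4\pi+o(1)$ and $\mathbb EF_\eps[\hat p_\eps]\le4\pi-2\pi a+Ca^2+o(1)$. Fix $a$ with $Ca^2\le\pi a$.

With probability tending to one, the heights $y_i^\pm$ are $L^{-3}$-separated. We can then choose a smooth $\zeta:\R\to[-1,1]$ with $\zeta(y_i^\pm)=\pm1$ and $\Lip(\zeta)\le CL^3$. The field
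\[
 \Phi(x):=\zeta(x_3)\,e_1\otimes\frac{2(-x_2,x_1,0)}{1+|x'|^2}
\]
takes values in $K$, since $|b_1|\le|b|^2$ on $\Z^3$. For every single-slip state $q=e_1\otimes e_3\,\theta$ we have $\langle\curl q,\Phi\rangle=\int4\zeta(x_3)(1+|x'|^2)^{-2}d\theta$. No derivative of $\zeta$ appears. Hence $\langle\curl\bar p_\eps,\Phi\rangle\to4\pi$, and $|\langle\curl(q-\bar p_\eps),\Phi\rangle|\le4\|q-\bar p_\eps\|$. By \eqref{eqsplit} and \eqref{eqdual},
\begin{equation}\label{eqcalib}
 F_\eps[q]\ge4\pi-4\|q-\bar p_\eps\|-o(1)
\end{equation}
uniformly in $q$ (if $F_\eps[q]>4\pi$ there is nothing to prove). With the bound on the mean, this shows that $F_\eps[\bar p_\eps]\to4\pi$ in probability. By Markov's inequality we can fix realizations for which \eqref{eqcalib} holds, $\bar p_\eps\weakto0$, $F_\eps[\bar p_\eps]\to4\pi$ and $F_\eps[\hat p_\eps]\le4\pi-a$.

Let $p_\eps^0$ minimize $F_\eps+R(\cdot-\bar p_\eps)$. It is stable at time $0$. By \eqref{eqcalib}, $\|p_\eps^0-\bar p_\eps\|\to0$ and $F_\eps[p^0_\eps]\to4\pi$. Suppose that $p_\eps(t)\weakto0$ for all $t$. Then the load terms in the energy inequality vanish in the limit, so
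\[
 F_\eps[p_\eps(5)]+5\|p_\eps(5)-\bar p_\eps\|\le4\pi+o(1).
\]
Again by \eqref{eqcalib}, $\|p_\eps(5)-\bar p_\eps\|\to0$ and $F_\eps[p_\eps(5)]\to4\pi$. We test the stability of $p_\eps(5)$ with $\hat p_\eps$. The work of the load and the dissipation both tend to $5\pi a$ and cancel. This leaves $4\pi\le4\pi-a$, a contradiction.
\end{proof}

\end{document}
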